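\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\del}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\bar g}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\IP}[1]{\left<#1\right>}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}

\begin{document}

\title{Isolated spacetime singularities of Ricci flow on arbitrary manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed manifold of dimension $n \geq 12$ carries a Ricci flow which is singular at exactly one point of spacetime, and is smooth on the same manifold before and after. The metrics stay uniformly equivalent and the scalar curvature stays bounded throughout. The solution is a limit of smooth Ricci flows which obey the same bounds and survive past the singular time. In particular, there is no estimate of Evans-Krylov type for Ricci flow on any of these manifolds. The main geometric input is the strict stability, without symmetry assumptions, of a nonflat Ricci-flat metric on $\R^{12}$.
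\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow on a closed manifold $M$ is a family of Riemannian metrics satisfying
\begin{align*}
\del_t g = -2\Rc.
\end{align*}
At a finite singular time the curvature tensor is unbounded \cite{Hamilton}, as is the Ricci tensor \cite{Sesum}, and in fact $\sup_M|\Rc|$ is not integrable in time \cite{He,Wang}. An integrable bound on the Ricci tensor implies that the metrics are uniformly equivalent,
\begin{align} \label{equiv}
C^{-1} g_M \leq g(t) \leq C g_M,
\end{align}
where $g_M$ is a fixed metric, and a basic regularity question is whether (\ref{equiv}) alone prevents singularities. It does for K\"ahler-Ricci flow, by Calabi's third order estimate (see \cite{SW}). In the Riemannian case, Simon's smoothing estimates \cite{Simon} apply when $C$ is close to $1$.

In this paper we consider the most favorable version of this question, a removable singularity problem. Suppose that the flow is already known to be smooth before, after and at the singular time, except at a single point of spacetime. Suppose also that (\ref{equiv}) holds and that the scalar curvature $R$ is bounded. Must the curvature be bounded? Our first result is that the answer is negative on every manifold of dimension at least twelve. We state it for the equation
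\begin{align} \label{gauged}
\del_t g = -2\Rc + L_W g,
\end{align}
which describes a Ricci flow spacetime in the sense of \cite{KL}, with time vector field $\del_t - W$. Throughout we set
\begin{align*}
\gamma = 5 - \sqrt{485/53} \in (1.97, 1.98).
\end{align*}

\begin{thm} \label{mainthm1} Let $(M^n, g_M)$ be a closed Riemannian manifold with $n \geq 12$, let $p \in M$, and let $k \geq 6$ be an integer. There exist $T, C > 0$ and a smooth solution $(g,W)$ of (\ref{gauged}) on
\begin{align*}
\left(M \times [-T,T]\right) \setminus \{(p,0)\}
\end{align*}
with the following properties.
\begin{enumerate}
\item The metrics satisfy (\ref{equiv}), and $|R| \leq C$.
\item The vector fields are uniformly Lipschitz: $|W| + |\N^{g_M} W| \leq C$.
\item For $0 < |t| \leq T$ one has $C^{-1}|t|^{-4k/\gamma} \leq \max_M |\Rm| \leq C|t|^{-4k/\gamma}$.
\end{enumerate}
One can arrange that $g(-T) = g_M$ outside any given neighborhood of $p$.
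\end{thm}

Property (2) allows us to remove $W$ without losing (\ref{equiv}).

\begin{cor} \label{maincor} Every closed manifold of dimension $n \geq 12$ carries a Ricci flow $\hat g$ on an interval $[-T,0)$ which satisfies (\ref{equiv}), has bounded scalar curvature, and converges smoothly away from one point as $t \to 0$, but has unbounded curvature.
\end{cor}

The second result is that the passage through the singularity is a limit of smooth flows.

\begin{thm} \label{mainthm2} The flow $\hat g$ of Corollary \ref{maincor} can be chosen so that there are smooth Ricci flows $\hat g_j$ on $M \times [-T,T]$ with $\hat g_j(-T) \to \hat g(-T)$ in $C^\infty$, which satisfy (\ref{equiv}) and $|R| \leq C$ uniformly in $j$, while $\max_M|\Rm(\hat g_j(0))| \to \infty$. In particular, the maximal existence time of Ricci flow on $M$ is not a continuous function of the initial metric.
\end{thm}

\begin{rmk} The closest earlier construction is that of Stolarski \cite{Stolarski}, who adapted the work of Vel\'azquez \cite{Velazquez} on mean curvature flow to produce singularities on $N^m \times S^{q+1}$, $q \geq 10$, modeled on a Ricci-flat cone over $N^m \times S^q$. That cone is not a topological manifold, so it is incompatible with (\ref{equiv}). Singularities with bounded scalar curvature were recently constructed in sufficiently high dimension \cite{OAI1}, and excluded in dimension four \cite{OAI2}. Theorem \ref{mainthm1} adds to these results the bound (\ref{equiv}), an arbitrary underlying manifold, and a smooth continuation on that manifold. We make no claim for $n < 12$.
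\end{rmk}

The singularity is modeled on a Ricci-flat metric $g_B$ on $\R^{12}$ which is asymptotic to the cone over Jensen's Einstein metric on $S^{11}$ \cite{Jensen}, and is therefore uniformly equivalent to the Euclidean metric. This metric is not new (see Chi \cite{Chi}, and B\"ohm \cite{Bohm} for the method). We reconstruct it in order to prove a lower bound for its sectional curvature (Proposition \ref{sec}), which is just strong enough to yield a maximum principle for arbitrary symmetric two-tensors. This is what frees us from symmetry assumptions on $M$.

We then fiber $g_B$ over $\R^{n-12}$, with a scale which nearly vanishes at one point of spacetime, and perturb to an exact solution. As in \cite{Velazquez,Stolarski}, the scale is matched to a solution of the linearized flow on the cone, and finitely many parameters in the initial data have to be adjusted. The linear estimate is proved by a blowup argument in weighted H\"older spaces, a method used for Ricci flow by Brendle-Kapouleas \cite{BK}. A last step is needed because the resulting bound on the perturbation does not give a Lipschitz bound for $W$. We recover this from the Bianchi identity (Proposition \ref{gaugeest}).

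The paper is organized as follows. In \S \ref{bckgrnd} we fix notation. In \S \ref{bubble} we construct $g_B$ and prove its stability, and in \S \ref{approx} we write down approximate solutions. Section \ref{estimates} contains the linear theory, and \S \ref{nonlinear} the construction of exact solutions with their gauge and scalar curvature estimates. The main theorems are deduced in \S \ref{mainsec}.

\section{Background} \label{bckgrnd}

\subsection{The Ricci-DeTurck flow}

For a symmetric two-tensor $h$ we write
\begin{align*}
\Delta_L h = \Delta h + 2\mathring R h - \Rc \circ h - h \circ \Rc, \qquad Bh = \divg h - \tfrac12 d \tr h.
\end{align*}
If $h$ has eigenvalues $h_i$, and $K_{ij}$ are the sectional curvatures in an orthonormal eigenbasis, then $\langle\mathring R h,h\rangle = \sum_{i \neq j} K_{ij}h_ih_j$. We let $\mu$ denote the largest eigenvalue of $\mathring R$. When $\Rc = 0$ the last sum equals $-\sum_{i<j}K_{ij}(h_i - h_j)^2$. This gives a well known estimate (cf. \cite[Chapter 12]{Besse}): for a Ricci-flat algebraic curvature tensor in dimension $m$,
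\begin{align} \label{fujitani}
\sec \geq -\kappa \quad \Longrightarrow \quad 0 \leq \mu \leq m\kappa.
\end{align}
On tensors which are trace free and divergence free, the linearization of $-2\Rc$ is $\Delta_L$. We also use the commutation formula
\begin{align} \label{commute}
B\Delta_L h = \Delta Bh + \Rc * \N h + \N\Rc * h.
\end{align}

Let $\bg(t)$ be a family of background metrics, and set $E = \del_t\bg + 2\Rc(\bg)$. With $g = \bg + h$ and DeTurck's choice \cite{DeTurck} of vector field $W^l = g^{ij}(\Gamma^l_{ij} - \bar\Gamma^l_{ij})$, equation (\ref{gauged}) becomes
\begin{align} \label{heq}
(\del_t - \Delta_L)h = -E + Q(h), \qquad Q(h) = (g^{ij} - \bg^{ij})\N_i\N_jh + \N h * \N h + \Rm * h * h.
\end{align}
Here the operators and curvature are those of $\bg$, and the contractions have coefficients depending smoothly on $h$. Identifying vectors and covectors by $\bg$, one has $W = Bh + h * \N h$.

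\subsection{Cohomogeneity one metrics on $\R^{12}$}

Write the unit round metric on $S^{11}$ as $g_V + g_H$, its vertical and horizontal parts for the Hopf fibration $S^3 \to S^{11} \to \mathbb{HP}^2$. We consider the $Sp(3)Sp(1)$-invariant metrics
\begin{align} \label{ansatz}
ds^2 + a(s)^2g_V + b(s)^2g_H.
\end{align}
Let $A = a^2/b^4$. Each orbit is a Riemannian submersion with totally geodesic fibers, whose O'Neill tensor satisfies $|\mathcal A_XU|^2 = A|X|^2|U|^2$ for $X$ horizontal and $U$ vertical. Its Ricci eigenvalues and scalar curvature are (\cite[Chapter 9]{Besse})
\begin{align*}
\rho_1 = \frac{2}{a^2} + 8A, \qquad \rho_2 = \frac{16}{b^2} - 6A, \qquad S = 3\rho_1 + 8\rho_2.
\end{align*}
Its principal curvatures are $k_1 = a'/a$ and $k_2 = b'/b$, and its mean curvature is $H = 3k_1 + 8k_2$. The Ricci tensor of (\ref{ansatz}) is diagonal by symmetry, and it vanishes if and only if
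\begin{align} \label{rf}
k_i' + Hk_i = \rho_i \quad (i = 1,2), \qquad H' + 3k_1^2 + 8k_2^2 = 0.
\end{align}

\section{A stable Ricci-flat metric} \label{bubble}

\subsection{Reduction to a planar system}

Define
\begin{align*}
\Gamma(u) = \frac{11(1-u)(7u-1)}{3 + 64u - 12u^2}, \qquad \psi(z) = 10 - \frac{24}{121}z^2,
\end{align*}
so that $11(\rho_2 - \rho_1) = \Gamma(a^2/b^2)S$. With a dot denoting $d/d\sigma$, consider the system
\begin{align} \label{planar}
\dot u = -2uz, \qquad \dot z = \psi(z)\left(\Gamma(u) - z\right).
\end{align}
At the equilibria $(1,0)$ and $(\frac17,0)$ the characteristic polynomial is $X^2 + 10X + 20u\Gamma'(u)$. Since $u\Gamma'$ takes the values $-\frac65$ and $\frac{42}{53}$ there, the eigenvalues are $2,-12$ and $-\gamma, \gamma - 10$ respectively.

\begin{lemma} \label{ode} There is a solution of (\ref{planar}) running from $(1,0)$ to $(\frac17,0)$ along which
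\begin{align} \label{wedge}
\tfrac17 < u < 1, \qquad \tfrac34\Gamma < z < \tfrac43\Gamma, \qquad z < \tfrac12, \qquad 9.9 < \psi \leq 10.
\end{align}
Near $\sigma = -\infty$ it is an analytic function of $e^{2\sigma}$. Near $\sigma = \infty$ one has, with all derivatives,
\begin{align} \label{odeexp}
\log(7u) = c_1e^{-\gamma\sigma} + O(e^{-2\gamma\sigma}), \qquad z = O(e^{-\gamma\sigma}), \qquad c_1 > 0.
\end{align}
\begin{proof} Let $D = 3 + 64u - 12u^2$. On $[\frac17,1]$ we have $\Gamma < \frac12$, because $142u^2 - 112u + 25 > 0$. Using $D \geq 52u$ and $D' > 0$ we also have
\begin{align*}
-2 < u\Gamma' = \frac{11u(88 - 66u - 352u^2)}{D^2} \leq \frac{11u(8 - 14u)}{D} < \frac{9}{10},
\end{align*}
where the last inequality amounts to $1432u^2 - 304u + 27 > 0$.

Take the branch of the unstable manifold of $(1,0)$ on which $u < 1$. This manifold is an analytic curve on which the flow is analytically linearizable, which gives the claim at $-\infty$. Along it $z/\Gamma \to \frac56$, so (\ref{wedge}) holds initially. The bound $z < \frac12$ persists because $\Gamma < \frac12$, and it implies $\psi > 9.9$. On the curves $z = \frac43\Gamma$ and $z = \frac34\Gamma$, with $z > 0$, we find respectively
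\begin{align*}
\dot z - \tfrac43\dot\Gamma = z\left(-\tfrac14\psi + \tfrac83u\Gamma'\right) < 0, \qquad \dot z - \tfrac34\dot\Gamma = z\left(\tfrac13\psi + \tfrac32u\Gamma'\right) > 0.
\end{align*}
As an equilibrium cannot be reached in finite time, (\ref{wedge}) holds for all $\sigma$. Since $\dot u < -\frac32u\Gamma$, the solution converges to $(\frac17,0)$.

This point is a node with $10 - \gamma > 2\gamma$. Hence $(u - \frac17,z)$ equals a multiple of the slow eigenvector times $e^{-\gamma\sigma}$, up to $O(e^{-2\gamma\sigma})$. By (\ref{wedge}) we have $\dot z \geq -\frac52z$, so the multiple is nonzero, and $c_1 > 0$ because $u > \frac17$.
\end{proof}
\end{lemma}

On $\R^{12} \setminus \{0\}$, with $r = |x|$, define
\begin{align*}
g_C = dr^2 + r^2\left(\tfrac{53}{245}g_V + \tfrac{53}{35}g_H\right), \qquad \mathbf e = r^2\left(8 \cdot \tfrac{53}{245}g_V - 3 \cdot \tfrac{53}{35}g_H\right).
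\end{align*}

\begin{prop} \label{gB} There is a smooth, nonflat, Ricci-flat metric $g_B$ on $\R^{12}$ of the form (\ref{ansatz}), whose volume form is a constant multiple of Lebesgue measure, such that
\begin{align} \label{gBexp}
\left|\del^j\left(g_B - g_C - r^{-\gamma}\mathbf e\right)\right| \leq C_jr^{-2\gamma - j} \qquad \text{for } r \geq 1,\ j \geq 0.
\end{align}
\begin{proof} Using the solution of Lemma \ref{ode}, define $a,b,\eta > 0$ and $s$ by
\begin{align*}
a^2 = e^{2\sigma}u^{8/11}, \qquad b^2 = e^{2\sigma}u^{-3/11}, \qquad S = 11\psi\eta^2, \qquad ds = \eta^{-1}d\sigma.
\end{align*}
Then
\begin{align} \label{princ}
k_1 = \left(1 - \tfrac{8}{11}z\right)\eta, \qquad k_2 = \left(1 + \tfrac{3}{11}z\right)\eta, \qquad H = 11\eta, \qquad \rho_2 - \rho_1 = \psi\Gamma\eta^2.
\end{align}
From $S' = -6\rho_1k_1 - 16\rho_2k_2$ we get $\dot S/S = -2 - \frac{48}{121}z\Gamma$, while $\dot\psi/\psi = -\frac{48}{121}z(\Gamma - z)$. Thus
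\begin{align} \label{etaeq}
\dot\eta/\eta = -1 - \tfrac{24}{121}z^2 = \psi - 11.
\end{align}
This is the last equation of (\ref{rf}), and it also gives $H' + H^2 = S$. Moreover $(z\eta)' + Hz\eta = \psi\Gamma\eta^2 = \rho_2 - \rho_1$. These two identities are equivalent to the other equations of (\ref{rf}).

Near $\sigma = -\infty$ the functions $u$ and $e^\sigma\eta$ are analytic in $e^{2\sigma}$ and tend to $1$. Hence, measuring $s$ from this end, $e^\sigma$, $a$ and $b$ are odd analytic functions of $s$ with derivative $1$ at $0$. If $g_E$ is the Euclidean metric with radial coordinate $s$, then (\ref{ansatz}) equals
\begin{align*}
\frac{b^2}{s^2}g_E + \frac{s^2 - b^2}{s^4}(s\,ds)^2 + \frac{a^2 - b^2}{s^4}s^4g_V.
\end{align*}
This is smooth at the origin, since $s\,ds$ and $s^4g_V$ have polynomial components.

Near $\sigma = \infty$, (\ref{odeexp}) and (\ref{etaeq}) give $\eta^{-1} = c_2e^\sigma(1 + O(e^{-2\gamma\sigma}))$. We take as radial coordinate $r = c_3(\int_0^sa^3b^8\,ds)^{1/12}$, with $c_3$ chosen so that $r\eta \to 1$. This change of coordinates is smooth at the origin and makes the volume form constant. Also, $r/(c_2e^\sigma)$ and $ds/dr$ are both $1 + O(r^{-2\gamma})$. Since $r^2S \to 110$ and $b^2S \to \frac{1166}{7}$, we have $b^2/r^2 \to \frac{53}{35}$. Therefore the metric is $g_C + \frac{1}{11}\log(7u)\mathbf e + O(r^{-2\gamma})$, and (\ref{gBexp}) holds after a rescaling. The metric is not flat because $g_C$ is not.
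\end{proof}
\end{prop}

\subsection{A curvature estimate}

We continue to write $\eta = H/11$. This function is comparable to $r^{-1}$.

\begin{prop} \label{sec} The metric $g_B$ satisfies $\sec \geq -\eta^2$, and hence $\mu \leq 12\eta^2$. The cone $g_C$ satisfies $\mu \leq \frac{528}{53}r^{-2} < 10r^{-2}$.
\begin{proof} We work at a point of $\R^{12} \setminus \{0\}$, and scale so that $\eta = 1$ there.

First consider a plane tangent to the orbit. Let $\omega_{HH},\omega_{HV},\omega_{VV}$ be the squared norms of the components of its unit bivector, so that these sum to $1$. Let $\kappa = (1-u)/b^2$ and $u = \cos^2\vartheta$. The orbit is isometric to a distance sphere in $\mathbb{HP}^3$, normalized so that $\kappa \leq \sec \leq 4\kappa$. This sphere has principal curvatures $\sqrt\kappa\cot\vartheta$ horizontally and $2\sqrt\kappa\cot2\vartheta$ vertically. By the Gauss equation in $\mathbb{HP}^3$, the intrinsic curvature of our plane is at least
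\begin{align*}
A + \kappa\,\omega_{HH} - \kappa(2 - u^{-1})\,\omega_{VV}.
\end{align*}
To obtain its curvature in $g_B$ we subtract $k_2^2\omega_{HH} + k_1k_2\omega_{HV} + k_1^2\omega_{VV}$. Now $\psi\Gamma = \rho_2 - \rho_1 = 2\kappa(7 - u^{-1})$, so (\ref{wedge}) and (\ref{princ}) give $k_1k_2 \leq 1$ and
\begin{align*}
\kappa \geq \frac{\psi\Gamma}{12} \geq \frac35z \geq k_2^2 - 1, \qquad \kappa(2 - u^{-1}) \leq \frac{\psi\Gamma}{12} \leq \frac{10}{9}z \leq 1 - k_1^2.
\end{align*}
It follows that for orthonormal $X,Y$ tangent to the orbit,
\begin{align} \label{tang}
\sec(X,Y) + 1 \geq A.
\end{align}

Next let $K_1,K_2$ be the curvatures of the planes spanned by $\del_s$ and a vertical, respectively horizontal, vector. Then $3K_1 + 8K_2 = 0$, and by (\ref{rf}) and (\ref{princ}),
\begin{align*}
K_1 = Hk_1 - \rho_1 - k_1^2 = \tfrac{8}{11}\psi\Gamma - \tfrac{72}{11}z - \tfrac{40}{121}z^2.
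\end{align*}
By (\ref{wedge}) this lies in $[-\frac32z,4z] \subset [-\frac34,2]$. Hence one of $1 + K_1$, $1 + K_2$ is at least $1$, and the other is at least $\frac14$. Write $X = X_V + X_H$. Since $\frac14\tau + (1 - \tau) - \frac94\tau(1 - \tau) = (1 - \frac32\tau)^2$, we obtain
\begin{align} \label{rad}
\sec(X,\del_s) + 1 \geq \tfrac94|X_V|^2|X_H|^2.
\end{align}

Lastly, the second fundamental form of the orbit is $k_2g - z\pi$, where $\pi(X,Y) = \IP{X_V,Y_V}$. On the orbit one has $(\N_X\pi)(Y,Z) = -\IP{\mathcal A_{X_H}Y_H,Z_V} - \IP{\mathcal A_{X_H}Z_H,Y_V}$. The Codazzi equation then gives
\begin{align} \label{cod}
|\Rm(\del_s,X,X,Y)|^2 = 9z^2\IP{\mathcal A_{X_H}Y_H,X_V}^2 \leq \tfrac94A|X_V|^2|X_H|^2.
\end{align}

Every plane has an orthonormal basis $X,\ \alpha_1\del_s + \alpha_2Y$ with $X,Y$ as above. Its curvature plus $1$ is a quadratic form in $(\alpha_1,\alpha_2)$, which is nonnegative by (\ref{tang})--(\ref{cod}). Together with (\ref{fujitani}) this proves the first claim.

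The curvature tensor of $g_C$ is Ricci-flat and vanishes on $\del_r$, so it may be regarded as an $11$-dimensional tensor. Passing to the limit in (\ref{tang}), where $r^2A \to \frac{5}{53}$, its sectional curvatures are at least $-\frac{48}{53}r^{-2}$. Now apply (\ref{fujitani}) again.
\end{proof}
\end{prop}

\subsection{Supersolutions}

From now on we fix $\beta = 2.8$.

\begin{lemma} \label{super} For each $\alpha \in (0,9)$ there is a smooth function $f_\alpha$ on $\R^{12}$, comparable to $(1+r)^{-\alpha}$ and with $|\del^jf_\alpha| \leq C_j(1+r)^{-\alpha-j}$, such that for some $c > 0$,
\begin{align*}
-\Delta_{g_B}f_\alpha \geq c(1+r)^{-2}f_\alpha.
\end{align*}
For $\alpha = \beta$ one can arrange that $-\Delta_{g_B}f_\beta \geq \left(2\mu + c(1+r)^{-2}\right)f_\beta$.
\begin{proof} By (\ref{etaeq}), a function of $\sigma$ has Laplacian $\eta^2(\ddot f + \psi\dot f)$. For a constant $\tau > 0$ put $F_\alpha = (\tau^2 + e^{2\sigma})^{-\alpha/2}$ and $q = e^{2\sigma}/(\tau^2 + e^{2\sigma})$. Then
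\begin{align*}
-\Delta F_\alpha = \alpha q\left(\psi - \alpha q + 2(1-q)\right)\eta^2F_\alpha \geq \alpha(\psi - \alpha)q\eta^2F_\alpha.
\end{align*}
As $q\eta^2$ is comparable to $(1+r)^{-2}$, the first claim follows.

For $\alpha = 5$ the coefficient on the right is at least $24.5\,q\eta^2$. Where $e^\sigma \geq 10\tau$ this exceeds $24.2\,\eta^2$, while $2\mu \leq 24\eta^2$. Where $e^\sigma \leq 10\tau$ it is at least $c\tau^{-2}$, while $\mu$ is bounded. So for small $\tau$ we have $-(\Delta + 2\mu)F_5 \geq c(1+r)^{-2}F_5$ everywhere. Since $\beta(10 - \beta) > 20$, the estimate for the cone in Proposition \ref{sec} shows that $F_\beta$ satisfies the same inequality outside a compact set. We take $f_\beta = F_\beta + C F_5$ with $C$ large.
\end{proof}
\end{lemma}

\section{Approximate solutions} \label{approx}

\subsection{Setup}

Fix $M,g_M,p,k$ as in Theorem \ref{mainthm1}, and coordinates $(x,y) \in \R^{12} \times \R^{n-12}$ centered at $p$. We identify tensors with their components in these coordinates, and rescalings act on these components as functions. Our parameters are a small $T > 0$ and $0 < \ve \leq \sqrt T$. Until \S \ref{gaugesec}, constants are independent of both.

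Let $K = 4k/\gamma - 1 > 11$. For $|t| \leq T$ define
\begin{gather*}
\ell = (\ve^4 + t^2 + |y|^4)^{1/4}, \qquad \lambda = \ell^{K+1}, \qquad d = (\ell^4 + r^4)^{1/4}, \qquad \vr = (\lambda^2 + r^2)^{1/2},\\
\xi = \vr/d, \qquad \delta = d^K, \qquad \theta = (\delta/\xi)^\gamma = d^{4k}\vr^{-\gamma}.
\end{gather*}
Thus $d$ is a regularized parabolic distance to $(p,0)$, and $\vr$ will be the curvature scale. We will use repeatedly that
\begin{align} \label{scales}
\delta \leq C\xi, \qquad \xi \leq C, \qquad \theta \leq C, \qquad \theta\xi^2 \leq C\delta^\gamma.
\end{align}
From here on, $Z = O(F)$ means that $|\del_t^i\del^jZ| \leq C_{ij}F\vr^{-2i-j}$ for all $i,j \geq 0$.

Let $g_0 = g_C + dy^2$, a Ricci-flat metric on $\{x \neq 0\}$, with Lichnerowicz Laplacian $\Delta_L^0$. For any function $\phi(r,y)$ the tensor $\phi\mathbf e$ is trace free and divergence free. So (\ref{gBexp}) and $\Rc(g_B) = 0$ force $\Delta_L^0(r^{-\gamma}\mathbf e) = 0$. Since $\mathbf e$ is parallel in the $r$ and $y$ directions, it follows that
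\begin{align*}
\Delta_L^0(\phi\mathbf e) = \left(\phi_{rr} + \frac{11}{r}\phi_r + \frac{\gamma(10 - \gamma)}{r^2}\phi + \Delta_y\phi\right)\mathbf e.
\end{align*}
The function $\lambda^\gamma = \ell^{4k}$ is a polynomial, so the sum
\begin{align*}
P = \sum_{j \geq 1}\frac{r^{2j-\gamma}\,(\del_t - \Delta_y)^j\ell^{4k}}{\prod_{i=1}^j2i(2i + 10 - 2\gamma)}
\end{align*}
is finite, and $\Phi = (\lambda/r)^\gamma + P$ satisfies
\begin{align} \label{caloric}
(\del_t - \Delta_L^0)(\Phi\mathbf e) = 0.
\end{align}
On $\{r \geq \lambda\}$ we have $P = O(\theta\xi^2)$ and $\Phi = O(\theta)$.

Set $g_\lambda(x) = g_B(x/\lambda)$, and fix a cutoff function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Near $p$ we define
\begin{align} \label{bgdef}
\bg = dy^2 + g_\lambda + \chi(r/\lambda)P\mathbf e - \chi(r/\ell)\left(g_\lambda - g_C - (\lambda/r)^\gamma\mathbf e\right).
\end{align}
The last two terms are $O(\delta^\gamma)$. Hence, on a small fixed ball about $p$ and for $T$ small, $\bg$ is uniformly equivalent to the Euclidean metric, and $2\lambda \leq \ell$. We keep (\ref{bgdef}) on a smaller ball $U$, and join it to $g_M$ by a fixed cutoff. We extend $d$ and $\vr$ to be comparable to $1$ outside $U$, and fix $d_0 > 0$ so that $\{d \leq d_0\}$ lies over $U$. Then $\bg$ is smooth on $M \times [-T,T]$, it is uniformly equivalent to $g_M$, and $\bg = O(1)$.

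\subsection{Estimate for the error}

\begin{lemma} \label{error} With $E = \del_t\bg + 2\Rc(\bg)$, one has
\begin{align*}
E = O(\theta^2d^{-2}), \qquad \del_t\bg,\ \Rc(\bg) = O(\theta d^{-2}), \qquad BE = O(\theta d^{-3}).
\end{align*}
\begin{proof} Outside $U$ there is nothing to prove. On $\{r \geq \ell\}$, $\vr$ is comparable to $d$ and $\bg = g_0 + \Phi\mathbf e + O(\theta^2)$, so the claims follow from (\ref{caloric}).

Suppose then that $r \leq \ell$, so that $\ell$ is comparable to $d$ and the last term of (\ref{bgdef}) vanishes. By (\ref{gBexp}) we have $(\lambda\del_\lambda)^jg_\lambda = O(\theta)$ for $j \geq 1$. Thus
\begin{align} \label{slow}
\del_yg_\lambda = O(\theta d^{-1}), \qquad \del_y^2g_\lambda,\ \del_tg_\lambda = O(\theta d^{-2}), \qquad \del_t\left(\chi(r/\lambda)P\mathbf e\right) = O(\theta\xi^2d^{-2}),
\end{align}
which gives the estimate for $\del_t\bg$.

On $(\R^{12},g_\lambda)$ the vector field $r\del_r$ is the gradient of a radial function $v$, and $\Delta v = 12$ because the volume form is constant. Hence $\lambda\del_\lambda g_\lambda = 2(g_\lambda - \N^2v)$ is trace free, and it is divergence free because $g_\lambda$ is Ricci-flat. Now let $G = dy^2 + g_\lambda$. The mixed components of $\Rc(G)$ are $\frac12(\divg - d\tr)\del_{y_i}g_\lambda$, computed on the fibers, and so they vanish. Since the fibers are Ricci-flat with constant volume form, the remaining components give
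\begin{align*}
2\Rc(G) = -\Delta_yg_\lambda + \del_yg_\lambda * \del_yg_\lambda = -\Delta_yg_\lambda + O(\theta^2d^{-2}).
\end{align*}
As $\bg - G = O(\theta\xi^2)$, we obtain $\Rc(\bg) = O(\theta d^{-2})$. This also proves the estimate for $E$ on $\{r \leq 2\lambda\}$, where $\theta$ is comparable to $1$.

On $\{2\lambda \leq r \leq \ell\}$ we have $G - g_0 = O(\theta)$, and so
\begin{align*}
2\Rc(\bg) = 2\Rc(G) - \Delta_L^0(P\mathbf e) + O(\theta^2\xi^2\vr^{-2}).
\end{align*}
By (\ref{gBexp}),
\begin{align*}
(\del_t - \Delta_y)g_\lambda = (\del_t - \Delta_L^0)\left((\lambda/r)^\gamma\mathbf e\right) + O(\theta^2d^{-2}).
\end{align*}
Combining the last three displays with (\ref{caloric}) gives $E = O(\theta^2d^{-2})$.

Finally, $BE = B(\del_t\bg)$ by the Bianchi identity. Fix a point with $r \leq \ell$, and let $G'$ be the product metric obtained from $G$ by freezing $\lambda$ at its value there. At this point
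\begin{align} \label{frozen}
|\del^j(\bg - G')| \leq C_j\xi\vr^{-j}.
\end{align}
By (\ref{slow}) and (\ref{frozen}), $B(\del_t\bg)$ agrees up to $O(\theta d^{-3})$ with the Bianchi operator of the fiber applied to $\del_tg_\lambda$, which is zero.
\end{proof}
\end{lemma}

\section{A priori estimates} \label{estimates}

In this section we invert the operator $\del_t - \Delta_L$ of $\bg$, uniformly in $\ve$. Where $\xi$ is small we use the maximum principle, and elsewhere we compare with the cone $g_0$.

\subsection{Barriers}

\begin{lemma} \label{barrier} Let $\alpha \in (0,9)$ and $m \in \R$. There is a smooth function $F$ comparable to $d^m\xi^{-\alpha}$, and a constant $c > 0$, such that for all sufficiently small $\xi_0$, on $\{\xi \leq \xi_0,\ d \leq d_0\}$ one has
\begin{align*}
(\del_t - \Delta)F \geq c\vr^{-2}F, \qquad \vr|\del F| + \vr^2|\del^2F| \leq CF.
\end{align*}
If $\alpha = \beta$ one has moreover $(\del_t - \Delta)F \geq \left(2\mu(\bg) + c\vr^{-2}\right)F$.
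\begin{proof} Let $F = d^{m+\alpha}\lambda^{-\alpha}f_\alpha(x/\lambda)$. For small $\xi_0$ we have $r \leq \ell$ on the region in question. Every term of $(\del_t - \Delta)F$ in which a derivative falls on $d$ or $\lambda$ is bounded by $C\xi\vr^{-2}F$. By (\ref{frozen}), so is the error made by replacing the Laplacian and curvature of $\bg$ by those of $G'$. Also $\mu(G') = \lambda^{-2}\mu(g_B)(x/\lambda)$. The claims now follow from Lemma \ref{super}.
\end{proof}
\end{lemma}

\subsection{The linearized flow on the cone}

Let $\rho^2 = r^2 + |y|^2$, and let $\mathcal H$ be the $L^2$ space of symmetric two-tensors on $(\R^n \setminus \{x = 0\},g_0)$ with weight $e^{-\rho^2/4}$. The operator $\mathcal L = \Delta_L^0 - \frac12\N_{\rho\del_\rho}$ is symmetric on compactly supported tensors. We control it by Hardy's inequality, as is usual for Ricci-flat cones (cf. \cite{HHS}).

\begin{lemma} \label{spectral} There are an orthonormal basis $\phi_i$ of $\mathcal H$ and real numbers $\nu_i \to \infty$ with the following property. Suppose $\del_t\omega = \Delta_L^0\omega$ for $t$ in an interval $J \subset (-\infty,0)$, and that for some $N$, locally uniformly in $t$,
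\begin{align} \label{growth}
|\omega| + r|\del\omega| + r^2|\del^2\omega| \leq Cr^{-\beta}(1 + \rho)^N.
\end{align}
Then the numbers
\begin{align*}
c_i(\omega) = |t|^{-\nu_i/2}\IP{\omega(|t|^{1/2}\,\cdot\,,t),\phi_i}_{\mathcal H}
\end{align*}
are independent of $t \in J$.
\begin{proof} All integrals are taken with the Gaussian weight. For compactly supported $\omega$, expanding $\int(\del_r|\omega| + 5|\omega|/r)^2 \geq 0$ gives
\begin{align*}
25\int r^{-2}|\omega|^2 \leq \int|\N\omega|^2 + \frac52\int|\omega|^2.
\end{align*}
Since $2\mu(g_0) < 20r^{-2}$, we get $-\IP{\mathcal L\omega,\omega} \geq \frac15\int|\N\omega|^2 - 2\int|\omega|^2$. The Christoffel symbols of $g_0$ are bounded by $C/r$, so the form norm is equivalent to the Euclidean Gaussian $H^1$ norm of the components. That space embeds compactly in $\mathcal H$. Hence the Friedrichs extension of $\mathcal L$ has an eigenbasis, $\mathcal L\phi_i = -\frac12\nu_i\phi_i$, with $\nu_i \to \infty$.

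The function $r^{-\beta-2}$ is locally square integrable on $\R^{12}$. Cutting off near $r = 0$ and near infinity, we see that a tensor satisfying (\ref{growth}) is in the form domain. Since also $\mathcal L\omega \in \mathcal H$, it is in the domain of $\mathcal L$. The coordinate vector fields are parallel along rays from the origin, so $\tilde\omega = \omega(|t|^{1/2}\,\cdot\,,t)$ satisfies $|t|\del_t\tilde\omega = \mathcal L\tilde\omega$. Pairing with $\phi_i$ proves the lemma.
\end{proof}
\end{lemma}

\subsection{The linear estimate}

Fix $\nu \in [3.9K,3.94K]$ different from all $\nu_i$, and define the weight
\begin{align*}
w = d^\nu\xi^{-\beta}.
\end{align*}
By (\ref{scales}) and Lemma \ref{error}, using $2\gamma > 3.94$ and $2\gamma - 2 < \beta$, we have
\begin{align} \label{weight}
w \leq C\delta^{3.9}\xi^{-2.8} \leq C\delta^{1.1}, \qquad E = O(w\vr^{-2}).
\end{align}

For $z \in M \times [-T,T]$ consider the points of $M \times [-T,T]$ within distance $c\vr(z)$ of $z$ in space and $c^2\vr(z)^2$ in time. For a small fixed $c$, the functions $\vr,d,w$ are comparable on this cylinder to their values at $z$. Rescale it parabolically to unit radius. For $j = 0,2$ let $|h|_{j,z}$ be the parabolic $C^{j,1/2}$ norm of the components of $h$ in the rescaled coordinates, and put
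\begin{align*}
\|h\|_2 = \sup_zw^{-1}|h|_{2,z}, \qquad \|f\|_0 = \sup_z\vr^2w^{-1}|f|_{0,z}.
\end{align*}

Let $I = \{i : \nu_i < \nu\}$, a finite set. By density we can choose smooth tensors $\zeta_i$, $i \in I$, compactly supported in $\{x \neq 0\}$, with $\IP{\zeta_i,\phi_j}_{\mathcal H} = \delta_{ij}$ for $i,j \in I$. Let $\mathcal V_T$ be the span of the tensors $\zeta_i(T^{-1/2}\,\cdot\,)$. On their supports at time $-T$, both $\vr$ and $d$ are comparable to $\sqrt T$. We study the problem
\begin{gather} \label{linear}
\begin{gathered}
(\del_t - \Delta_L)h = f, \qquad h(-T) \in \mathcal V_T,\\
\IP{(1_Uh)(\ve\,\cdot\,,-\ve^2),\phi_i}_{\mathcal H} = 0 \quad \text{for } i \in I.
\end{gathered}
\end{gather}

\begin{prop} \label{linprop} If $T$ is sufficiently small and $0 < \ve \leq \sqrt T$, then for every $f$ with $\|f\|_0 < \infty$ the problem (\ref{linear}) has a unique solution on $M \times [-T,T]$, and $\|h\|_2 \leq C\|f\|_0$.
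\begin{proof} It suffices to prove the estimate. Indeed, the initial value problem is uniquely solvable. For $f = 0$ the estimate shows that the map $\mathcal V_T \to \R^I$, which takes initial data to the pairings in (\ref{linear}), is injective. It is therefore bijective.

Since $\bg = O(1)$, the Schauder estimates apply uniformly on the rescaled cylinders. The initial data lie, after rescaling, in a fixed finite dimensional space, on which all norms are equivalent. Hence
\begin{align*}
\|h\|_2 \leq C\left(\sup|h|/w + \|f\|_0\right).
\end{align*}
If the estimate fails, we thus obtain $T_j \to 0$, $\ve_j \leq \sqrt{T_j}$ and solutions $h_j$ with
\begin{align*}
\sup|h_j|/w = 1, \qquad \|h_j\|_2 \leq C, \qquad \|f_j\|_0 \to 0.
\end{align*}

\emph{Step 1: Choice of base points.} By Kato's inequality and Lemma \ref{error}, wherever $h_j \neq 0$ we have
\begin{align*}
(\del_t - \Delta)|h_j| \leq \left(2\mu(\bg) + C\xi^2\vr^{-2}\right)|h_j| + |f_j|.
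\end{align*}
Let $F$ be the barrier of Lemma \ref{barrier} with $(\alpha,m) = (\beta,\nu)$, which is comparable to $w$. Take $\xi_0$ so small that the term $C\xi^2\vr^{-2}$ is absorbed, and that the initial data vanish on $\Omega = \{\xi \leq \xi_0,\ d \leq d_0\}$. If $|h_j|/F$ has a positive maximum over $\Omega$ at a point with $\xi < \xi_0$ and $d < d_0$, then this maximum is at most $C\|f_j\|_0$. It follows that for large $j$ there are points $z_j$, with $\xi \geq \xi_0$ or $d \geq d_0$, at which $|h_j| \geq cw$.

Let $d_j = d(z_j)$. In either case $\vr(z_j) \geq cd_j$. Suppose $d_j^2/T_j \to \infty$ along a subsequence. Then $h_j(-T_j)$ vanishes at the spatial position of $z_j$, and integrating the bound $|\del_th_j| \leq Cw\vr^{-2}$ gives $|h_j|/w \leq CT_j/d_j^2 \to 0$ at $z_j$. This is impossible, so $d_j^2 \leq CT_j \to 0$.

\emph{Step 2: The blowup limit.} Define
\begin{align*}
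\omega_j(x,y,t) = d_j^{-\nu}h_j(d_jx,d_jy,d_j^2t).
\end{align*}
After passing to a subsequence, $T_j/d_j^2 \to T_* \in (0,\infty]$ and $\ve_j/d_j \to \ve_* \in [0,1]$, with $\ve_*^2 \leq T_*$. The rescaled background metrics converge smoothly to $g_0$ on $\{x \neq 0\}$. By the Arzel\`a-Ascoli theorem, a subsequence of $\omega_j$ converges to a solution of $\del_t\omega = \Delta_L^0\omega$ for $|t| \leq T_*$, the endpoints being included if $T_*$ is finite. It satisfies
\begin{align} \label{limitbd}
|\omega| + r|\del\omega| + r^2|\del^2\omega| \leq Cr^{-\beta}\left(\ve_* + |t|^{1/2} + \rho\right)^{\nu+\beta}.
\end{align}
Since $\lambda/d \to 0$ at $z_j$, the rescaled base points stay in a compact set disjoint from $\{x = 0\}$. Hence $\omega \not\equiv 0$.

\emph{Step 3: Rigidity.} Consider the constants $c_i = c_i(\omega)$ of Lemma \ref{spectral}. By (\ref{limitbd}),
\begin{align} \label{coeff}
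|c_i| \leq C|t|^{(\nu - \nu_i)/2} \qquad \text{for all negative } t \text{ with } \ve_*^2 \leq |t| \leq T_*.
\end{align}
We claim that $c_i = 0$ for $i \in I$. If $\ve_* = 0$ this follows by letting $t \to 0$ in (\ref{coeff}). If $\ve_* > 0$ it follows by passing to the limit in the last condition of (\ref{linear}), using dominated convergence.

If $T_* = \infty$, letting $t \to -\infty$ in (\ref{coeff}) shows that $c_i = 0$ for $i \notin I$ as well. If $T_* < \infty$, then $\omega(T_*^{1/2}\,\cdot\,,-T_*)$ is a combination of the $\zeta_i$ which is orthogonal to $\phi_i$ for all $i \in I$. It therefore vanishes, and again all $c_i$ are zero. Thus $\omega = 0$ for $t < 0$. Applying Lemma \ref{spectral} to time translates of $\omega$, we conclude that $\omega \equiv 0$. This is a contradiction.
\end{proof}
\end{prop}

\section{The nonlinear equation} \label{nonlinear}

\subsection{Existence}

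\begin{prop} \label{exist} If $T$ is sufficiently small, then for every $0 < \ve \leq \sqrt T$ equation (\ref{heq}) has a smooth solution on $M \times [-T,T]$ with $h(-T) \in \mathcal V_T$, $|h|_{\bg} \leq \frac12$ and $h = O(w)$.
\begin{proof} Let $\mathcal X$ be the Banach space of tensors with $\|h\|_2 < \infty$ and $h(-T) \in \mathcal V_T$. Put $|h|_{1,z} = |h|_{0,z} + \vr(z)|\del h|_{0,z}$. We claim that
\begin{align} \label{small}
\sup_z|h|_{1,z} \leq o(1)\|h\|_2 \qquad \text{for } h \in \mathcal X,
\end{align}
where $o(1) \to 0$ as $T \to 0$, uniformly in $\ve$.

Fix $d_1 > 0$. If $d(z) \leq d_1$, then $|h|_{1,z} \leq Cd_1^{1.1K}\|h\|_2$ by (\ref{weight}). If $d(z) \geq d_1$ and $T$ is small, then the initial data vanish over the cylinder at $z$, so $|h| \leq C(d_1)T\|h\|_2$ on it. By interpolation in space, $|\del h| \leq C(d_1)T^{1/2}\|h\|_2$ there. Both $h$ and $\del h$ are Lipschitz for the parabolic distance with constant $C(d_1)\|h\|_2$. Hence $|h|_{1,z} \leq C(d_1)T^{1/4}\|h\|_2$. As $d_1$ is arbitrary, (\ref{small}) follows.

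Since $\Rm(\bg) = O(\vr^{-2})$, the form of $Q$ gives, when $|h|_{1,z}$ and $|h'|_{1,z}$ are small,
\begin{align*}
\vr^2|Q(h) - Q(h')|_{0,z} \leq C\left(|h|_{1,z} + |h'|_{1,z}\right)|h - h'|_{2,z} + C\left(|h|_{2,z} + |h'|_{2,z}\right)|h - h'|_{1,z}.
\end{align*}
So on a ball of any fixed radius in $\mathcal X$ we have $\|Q(h) - Q(h')\|_0 \leq o(1)\|h - h'\|_2$.

Let $\mathcal S$ be the solution operator of Proposition \ref{linprop}. By (\ref{weight}), $\|\mathcal SE\|_2 \leq C_0$ with $C_0$ independent of $T$ and $\ve$. For small $T$, the map $h \mapsto \mathcal S(-E + Q(h))$ is therefore a contraction of the ball of radius $2C_0$. Its fixed point solves (\ref{heq}), and $|h|_{\bg} \leq \frac12$ by (\ref{small}).

Lastly, regard (\ref{heq}) as a linear system for $h$, with principal part $\del_t - g^{ij}\del_i\del_j$ and coefficients depending on $h$ and $\del h$. The source is $O(w\vr^{-2})$ and the initial data are $O(w)$. Iterating the Schauder estimates on the rescaled cylinders gives $h = O(w)$.
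\end{proof}
\end{prop}

Let $g = \bg + h$. Then $|\Rm(g)| \leq C\vr^{-2}$. Choose $x_0$ with $\Rm(g_B)(x_0) \neq 0$. At the point $(x,y) = (\lambda x_0,0)$, (\ref{frozen}) gives $|\Rm(g)| \geq (c - C\xi - Cw)\lambda^{-2}$, and there $\xi$ and $w$ tend to zero uniformly with $T$. So for small $T$,
\begin{align} \label{rate}
C^{-1}(\ve^4 + t^2)^{-2k/\gamma} \leq \max_M|\Rm(g(t))| \leq C(\ve^4 + t^2)^{-2k/\gamma}.
\end{align}

\subsection{Estimate for the gauge} \label{gaugesec}

We now fix $T$. Constants may depend on $T$, but not on $\ve$. The bound $h = O(w)$ only gives $W = O(w\vr^{-1})$, and $w\vr^{-2}$ is not uniformly bounded. To improve it we introduce the weight
\begin{align*}
\hat w = \delta^{1.7}\xi^{1/2}.
\end{align*}
By (\ref{scales}) and (\ref{weight}) we have $w^2 \leq C\hat w(\delta/\xi)^{6.1}$ and $w \leq C\xi$. Using also $K > 10$, we obtain
\begin{align} \label{what}
w^2 + \delta^\gamma w + \delta^\gamma\xi + \delta^{2\gamma} \leq C\hat w, \qquad \hat w\vr^{-2} = d^{-2}\delta^{1.7}\xi^{-3/2} \leq Cd^{K/5 - 2} \leq C.
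\end{align}
Moreover, for fixed $\xi_1,d_1 > 0$,
\begin{align} \label{outside}
w + \delta^\gamma \leq C(\xi_1,d_1)\hat w \qquad \text{wherever } \xi \geq \xi_1 \text{ or } d \geq d_1.
\end{align}

\begin{prop} \label{gaugeest} The DeTurck vector field satisfies $|W| + |\N^{g_M}W| \leq C$.
\begin{proof} Let $V = Bh = O(w\vr^{-1})$. We apply $B$ to (\ref{heq}). The commutator of $B$ with $\del_t$ is a sum of terms $\del_t\bg * \N h$ and $\N\del_t\bg * h$. So by (\ref{commute}) and Lemma \ref{error},
\begin{align*}
(\del_t - \Delta)V = -BE + BQ(h) + O(\theta d^{-2}w\vr^{-1}) = O\left(\vr^{-3}(\theta\xi^3 + w^2 + \theta\xi^2w)\right).
\end{align*}
By (\ref{scales}) and (\ref{what}) the right side is $O(\hat w\vr^{-3})$. In particular, wherever $V \neq 0$,
\begin{align*}
(\del_t - \Delta)|V| \leq C\xi^2\vr^{-2}|V| + C\hat w\vr^{-3}.
\end{align*}

Now $\hat w\vr^{-1} = d^{1.7K-1}\xi^{-1/2}$ is comparable to a barrier $F$ from Lemma \ref{barrier}. Take $\xi_1$ small and $d_1 < \min(d_0,\sqrt T)$. The region $\{\xi < \xi_1,\ d < d_1\}$ does not meet $t = \pm T$, and outside it $|V| \leq CF$ by (\ref{outside}). If $|V|/F$ has its maximum over the closure of this region at an interior point, the differential inequality bounds that maximum. Hence $|V| \leq C\hat w\vr^{-1}$ everywhere.

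Interior estimates on the rescaled cylinders then give $|\del V| \leq C\hat w\vr^{-2}$ in the region, and outside it this holds by (\ref{outside}). Since $W = V + O(w^2\vr^{-1})$, the proposition follows from (\ref{what}).
\end{proof}
\end{prop}

\subsection{Estimate for the scalar curvature}

\begin{prop} \label{scalar} The scalar curvature of $g$ satisfies $|R| \leq C$.
\begin{proof} Along (\ref{gauged}) one has
\begin{align*}
(\del_t - \Delta_g - W)R = 2|\Rc|^2.
\end{align*}
The initial metrics are uniformly bounded in $C^2$, so the lower bound follows from the maximum principle.

By Lemma \ref{error}, (\ref{scales}) and $h = O(w)$, we have $|\Rc(g)| \leq C(w + \delta^\gamma)\vr^{-2}$. Hence $|\Rc|^2 \leq C\hat w\vr^{-4}$ by (\ref{what}). Let $F$ be the barrier of Lemma \ref{barrier} comparable to $\hat w\vr^{-2} = d^{1.7K-2}\xi^{-3/2}$. Since $|(\Delta_g + W - \Delta_{\bg})F| \leq Cw\vr^{-2}F$, for small $\xi_1$ and $d_1$ we have
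\begin{align*}
(\del_t - \Delta_g - W)F \geq c\vr^{-2}F \qquad \text{on } \{\xi < \xi_1,\ d < d_1\}.
\end{align*}
Outside this region $|R| \leq C\hat w\vr^{-2}$ by (\ref{outside}). The maximum principle applied to $R/F$ gives $R \leq C\hat w\vr^{-2} \leq C$.
\end{proof}
\end{prop}

\section{Proofs of the main theorems} \label{mainsec}

Write $(g_\ve,W_\ve)$ for the solutions of (\ref{gauged}) constructed in \S \ref{nonlinear}. They are smooth on $M \times [-T,T]$, and satisfy (\ref{equiv}) uniformly in $\ve$.

\begin{proof}[Proof of Theorem \ref{mainthm1}] On a compact set not containing $(p,0)$, the function $\vr$ has a positive lower bound independent of $\ve$. Since $g_\ve = O(1)$, all derivatives of $g_\ve$ and $W_\ve$ are uniformly bounded there. Hence along a sequence $\ve_j \to 0$ they converge smoothly, away from $(p,0)$, to a solution $(g,W)$ of (\ref{gauged}). The bound (\ref{equiv}) passes to the limit, as do Proposition \ref{scalar}, Proposition \ref{gaugeest} and (\ref{rate}). These give (1)--(3). Finally, $\bg - g_M$ and $h(-T)$ are supported in the ball chosen in \S \ref{approx}, which can be taken as small as we like.
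\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}] Let $\varphi_t$, $-T \leq t < 0$, be the flow of $-W$ with $\varphi_{-T} = \mathrm{Id}$. Then $\hat g(t) = \varphi_t^*g(t)$ is a smooth Ricci flow with bounded scalar curvature and unbounded curvature. By (2) and Gronwall's inequality, the maps $\varphi_t$ are uniformly bi-Lipschitz for $g_M$, so $\hat g$ satisfies (\ref{equiv}). They also converge uniformly to a bi-Lipschitz homeomorphism $\varphi_0$. Trajectories starting in a compact subset of $M \setminus \{\varphi_0^{-1}(p)\}$ stay in a compact set on which $g$ and $W$ are smooth. So $\hat g(t)$ converges smoothly there as $t \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}] Let $\hat g_j$ be the pullback of $g_{\ve_j}$ by the flow of $-W_{\ve_j}$ starting from the identity at time $-T$. These are smooth Ricci flows on $[-T,T]$, and $\hat g_j(-T) = g_{\ve_j}(-T) \to \hat g(-T)$ smoothly. The diffeomorphisms are uniformly bi-Lipschitz by Proposition \ref{gaugeest}, so (\ref{equiv}) holds uniformly in $j$. The curvature statements follow from Proposition \ref{scalar} and (\ref{rate}). The flow starting at $\hat g_j(-T)$ exists for time at least $2T$, whereas the flow starting at $\hat g(-T)$ exists for time exactly $T$.
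\end{proof}

\begin{rmk} Integrating $-W$ backward from time $T$ gives a smooth Ricci flow on $M \times (0,T]$ satisfying (\ref{equiv}). Its limit at $t = 0$ is isometric to that of $\hat g$, by a bi-Lipschitz homeomorphism of $M$ which is smooth away from one point. We do not know that this map is smooth at the remaining point, which is why Theorem \ref{mainthm1} is stated for (\ref{gauged}).
\end{rmk}

\begin{rmk} The dimension enters through Lemma \ref{super}. On $\R^m$, Hardy's constant $(m-2)^2/4$ has to exceed the constant $2m$ coming from (\ref{fujitani}) and the bound $\sec \geq -\eta^2$. This first happens for $m = 12$, where the two numbers are $25$ and $24$. The present argument would need a finer stability inequality to treat arbitrary manifolds of lower dimension.
\end{rmk}

\end{document}
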